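\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[T1]{fontenc}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection.\Alph{equation}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Mb}{\overline M}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\rk}{rk}

\title{Grauert--Riemenschneider vanishing for liftable threefolds}
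\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent\textbf{Abstract.}
Let $V$ be a $p$-adic discrete valuation ring of ramification index $e$. We prove that Grauert--Riemenschneider vanishing holds for all generically finite projective morphisms from smooth threefolds over $V$ if and only if $e<p-1$. We deduce Kawamata--Viehweg vanishing in characteristic $p\geq 3$ for the reduction of a big, globally generated line bundle on a smooth projective threefold over the Witt vectors.
\end{small}

\bigskip

Esnault and Viehweg asked whether Kawamata--Viehweg vanishing holds, in degrees less than $p$, on a smooth variety of characteristic $p$ which lifts modulo $p^2$ \cite[\S 11]{EV}. The answer is known to be positive for surfaces \cite[cor.~2.8]{DI}, and when a suitable normal crossings divisor lifts along with the variety \cite[prop.~11.5]{EV}. Its local counterpart is Grauert--Riemenschneider vanishing. We determine exactly over which $p$-adic bases the latter holds for smooth threefolds, and we answer the question in dimension three when the morphism defined by the line bundle lifts to the Witt vectors. The main tools are the prismatic cohomology of Bhatt and Scholze \cite{BS} and Artin's vanishing theorem on the generic fibre.

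\section{Statement of the results}

Let $k$ be an algebraically closed field of characteristic $p>0$, and put $W=W(k)$. Let $V$ be a complete discrete valuation ring of characteristic $0$ with residue field $k$, uniformizer $\pi$ and absolute ramification index $e$. Let $K$ be its fraction field and $C$ a completed algebraic closure of $K$.

Consider a smooth $V$-scheme $\cX$ of pure relative dimension $n\geq 3$, and a projective morphism $f:\cX\to\cZ$ of $V$-schemes of finite type. We write $f:X\to Z$ for the morphism between special fibres, and $\omega_{\cX}=\Omega^n_{\cX/V}$. We call $f$ \emph{generically finite} if it is quasi-finite on a dense open subset of $X$ and on a dense open subset of $\cX_K$. In that case the sheaves $R^jf_*\omega_{\cX}$ with $j>0$ vanish on $\cZ_K$ by \cite{GR}. By Nakayama's lemma, they all vanish if and only if the sheaves $R^jf_*\omega_X$ with $j>0$ all vanish.

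\begin{theorem}\label{main}
The following conditions on $V$ are equivalent.
\begin{enumerate}
\item[(i)] One has $e<p-1$.
\item[(ii)] For every smooth $V$-scheme $\cX$ of relative dimension $3$ and every projective, generically finite morphism $f:\cX\to\cZ$, one has $R^jf_*\omega_{\cX}=0$ for all $j>0$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the singularities of $\cZ$ or of the exceptional locus. The implication (i)$\Rightarrow$(ii) is proved in Section~3, and its converse in Section~5. In higher dimension our method requires a topological hypothesis in characteristic zero.

\begin{theorem}\label{higher}
Suppose that $V=W$ and $n\leq p$, that $f$ is generically finite, and that only finitely many fibres of $X\to Z$ have dimension $\geq2$. Suppose that $H^m_{\text{\'et}}(f^{-1}(z),\Z_p)$ is torsion-free for all $m>n$ and all $z\in\cZ(C)$. Then $R^jf_*\omega_{\cX}=0$ for all $j>0$.
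\end{theorem}

The top cohomology group of a proper scheme over $C$ is torsion-free. Hence the last hypothesis holds whenever the fibres of $f_C$ have dimension $\leq (n+1)/2$, and in particular when $n=3$.

\begin{corollary}\label{kv}
Suppose $p\geq3$. Let $\cX$ be a connected smooth projective $W$-scheme, let $f:\cX\to\cZ$ be a morphism to a projective $W$-scheme with $\dim f(X)\geq3$, and let $A$ be an ample line bundle on $Z$. Then
$$H^b(X,f^*A^{-1})=0\qquad\text{for } b\leq 2 .$$
In particular, if $\dim X=3$ and $\cL$ is a globally generated line bundle on $\cX$ whose restriction $L$ to $X$ is big, then $H^j(X,\omega_X\otimes L)=0$ for $j>0$, and
$$H^0(\cX,\omega_{\cX}\otimes\cL)\otimes_Wk\;\xrightarrow{\ \sim\ }\;H^0(X,\omega_X\otimes L).$$
\end{corollary}

For contractions to points, it suffices to lift the variety.

\begin{corollary}\label{isolated}
Suppose $p\geq3$, and let $X$ be a threefold which is the special fibre of a smooth projective $W$-scheme. Let $f:X\to Z$ be a birational morphism to a normal projective variety, which is an isomorphism over the complement of a finite subset of $Z$. Then $R^jf_*\omega_X=0$ and $H^j(X,\omega_X\otimes f^*A)=0$ for all $j>0$ and all ample line bundles $A$ on $Z$.
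\end{corollary}

Both corollaries are proved in Section~4.

\begin{remark}
Without a lifting, Grauert--Riemenschneider vanishing fails for threefolds in every positive characteristic \cite{HK}; see also \cite{BBK}. The earlier positive results that we know of restrict the singularities of the target. They require it to be regular \cite{CR}, or to be a klt or $F$-pure threefold in characteristic $p>5$ \cite{BK,Ka}. There are also versions which hold up to finite covers \cite{Bh}, and for Witt canonical sheaves up to torsion \cite{Ba}.
\end{remark}

\begin{remark}
We do not settle the question of Esnault and Viehweg in full. Our proof uses the generic fibre, so a lifting modulo $p^2$ is not enough for it. It also does not cover nef line bundles which are not pulled back from ample ones.
\end{remark}

\section{Comparison and vanishing}

This section collects the facts on which the proofs rest.

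\subsection{Duality and small fibres}\label{dual}
Let $X$ be smooth of pure dimension $n$ over $k$, and let $f:X\to Z$ be a projective morphism of $k$-schemes of finite type. Let $\Sigma\subset Z$ be a finite set of closed points, and put $D=f^{-1}(\Sigma)$. For a vector bundle $\mathcal F$ on $X$, Grothendieck duality and local duality show that $H^j_D(X,\mathcal F)$ is the Matlis dual of the completion of $R^{n-j}f_*(\mathcal F^\vee\otimes\omega_X)$ along $\Sigma$. When $X$ is projective, this is compatible with Serre duality.

The next lemma is a standard application of the trace of the Frobenius morphism $F$.

\begin{lemma}\label{small}
If $f:X\to Z$ is generically finite and its fibres have dimension $\leq1$, then $R^1f_*\omega_X=0$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is affine and $X$ is connected. Since $f$ is generically finite, every line bundle on $X$ has a nonzero section. By Serre vanishing there is therefore an effective divisor $\Gamma$ with $H^1(X,\omega_X(-\Gamma))=0$. Since $X$ is smooth, the trace $F^r_*(\omega_X(-\Gamma))\to\omega_X$ is surjective for large $r$. It is also surjective on $H^1$, because $H^2$ vanishes on all coherent sheaves.
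\end{proof}

\subsection{The theorem of Deligne and Illusie}
Let $U$ be a smooth $k$-scheme of dimension $\leq p$ which lifts to $W_2(k)$. It need not be proper. By \cite[cor.~2.3]{DI}, the complex $F_*\Omega_U^\bullet$ is isomorphic to $\bigoplus_i\Omega^i_U[-i]$ in the derived category of $\cO_U$-modules. Consequently
\begin{equation}\label{DI1}
\dim H^m_{\rm dR}(U/k)=\sum_{i+j=m}h^j(U,\Omega^i).
\end{equation}
Now twist the decomposition by $L^{-1}$, where $L$ is any line bundle. The Hodge spectral sequence and induction on $r\geq0$ give
\begin{equation}\label{DI2}
\sum_{i+j=m}h^j(U,\Omega^i\otimes L^{-1})\;\leq\;\sum_{i+j=m}h^j(U,\Omega^i\otimes L^{-p^r}).
\end{equation}
Infinite dimensions are allowed in both formulas. Finally, if $U$ is smooth projective of any pure dimension, lifts to $W_2(k)$, and $L$ is ample, then $H^b(U,L^{-1})=0$ for $b<\min(\dim U,p)$ \cite[cor.~2.8]{DI}.

\subsection{Prismatic cohomology}\label{prism}
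Put $\fS=W[[u]]$. Let $\varphi$ be the lift of Frobenius to $\fS$ with $\varphi(u)=u^p$; it is finite and flat. Let $E\in\fS$ be the Eisenstein polynomial of $\pi$, so that $\fS/E=V$ and $E\equiv u^e$ modulo $p$. Quotients of complexes will be taken in the derived sense.

Let $\fX$ be a quasi-compact, separated, smooth $p$-adic formal $V$-scheme of relative dimension $n$. Its prismatic cohomology $M$ relative to $(\fS,(E))$ is a derived $(p,u)$-complete complex of $\fS$-modules. It has a Frobenius map $\varphi^*M\to M$, which is an isomorphism after inverting $E$. The following properties come from \cite[th.~1.8 and th.~15.3]{BS}. None of them requires properness.

\begin{enumerate}
\item[(P1)] The complex $\Mb=M/E$ has a filtration $\Mb^{\leq0}\to\cdots\to\Mb^{\leq n}=\Mb$ by complexes of $V$-modules, with graded pieces $R\Gamma(\fX,\Omega^i)[-i]$.

\item[(P2)] One has $(\varphi^*M)/E\simeq R\Gamma_{\rm dR}(\fX/V)$.

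\item[(P3)] There are complexes of $\fS$-modules $N^n\to\cdots\to N^0=\varphi^*M$ such that the cone of $N^{i+1}\to N^i$ is $\Mb^{\leq i}$. There are $\fS$-linear maps $\varphi_i:N^i\to M$. The map $\varphi_n$ is an isomorphism, and the cone of $\varphi_{n-1}$ is $R\Gamma(\fX,\Omega^n)[-n]$.

\item[(P4)] Map $k[[u]]$ to $\cO_C^\flat$ by sending $u$ to a system of $p$-power roots of $\pi$. Then $R\Gamma_{\text{\'et}}(\fX_C,\F_p)$ is the fibre of $\varphi-1$ on $\big((M/p)\widehat\otimes^L_{k[[u]]}\cO_C^\flat\big)[1/u]$.
\end{enumerate}

Property (P3) describes the Nygaard filtration. Explicitly, represent the sheaf of prismatic cohomology by an $E$-torsion-free complex $\mathcal K$. The Frobenius identifies $\varphi^*\mathcal K$ with the d\'ecalage $\eta_E\mathcal K$. Then $N^i=R\Gamma(\fX,\eta_E\mathcal K\cap E^i\mathcal K)$, and $\varphi_i$ is division by $E^i$.

We also use two facts about $\fS$-modules. First, a derived $(p,u)$-complete module $H$ is generated by $\dim_k(H\otimes_{\fS} k)$ elements if this number is finite (derived Nakayama lemma). Second, if $H$ is finitely generated and $(\varphi^*H)[1/E]\simeq H[1/E]$, then $H[1/p]$ is free over $\fS[1/p]$ \cite[prop.~4.3]{BMS}.

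\subsection{\'Etale cohomology of the generic fibre}\label{etale}
Artin's vanishing theorem states that a constructible sheaf on an affine $C$-scheme of finite type has no cohomology in degrees above the dimension of its support \cite[exp.~XIV]{SGA}.

Let $f:\cX\to\cZ=\Spec B$ be as in Section~1, and let $\fX$ be the $p$-adic completion of $\cX$. Write the henselization of $B\otimes_V\cO_C$ along $p$ as a filtered colimit of \'etale algebras $B_\alpha$, and put $S_\alpha=\Spec B_\alpha[1/p]$. Then
\begin{equation}\label{tube}
H^m_{\text{\'et}}(\fX_C,\F_p)=\varinjlim_\alpha H^m_{\text{\'et}}(\cX\times_{\cZ}S_\alpha,\F_p).
\end{equation}
Indeed, the left side is the cohomology of $X$ with coefficients in the nearby cycles \cite[th.~3.5.13]{Hu}. Nearby cycles commute with $Rf_*$ by proper base change. One then applies Gabber's affine analogue of proper base change \cite{Ga} on $\cZ$.

\section{Proof of the vanishing theorems}

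We prove Theorem~\ref{higher} and the implication (i)$\Rightarrow$(ii) of Theorem~\ref{main} together. Let $\Sigma\subset\cZ$ be the closed subset over which the fibres of $f$ have dimension $\geq2$. In both situations $f$ is generically finite and the following conditions hold:
\begin{enumerate}
\item[(a)] $e(n-2)<p-1$;
\item[(b)] $\Sigma\cap Z$ is finite;
\item[(c)] $H^m_{\text{\'et}}(f^{-1}(z),\Z_p)$ is torsion-free for $m>n$ and $z\in\cZ(C)$.
\end{enumerate}
For $n=3$, condition (b) holds because the locus where $X\to Z$ is not quasi-finite has dimension $\leq2$.

We shall show that prismatic cohomology is finite and free in degrees $>n$. The idea of deducing coherent vanishing in mixed characteristic from Artin vanishing on the generic fibre appears in Bhatt's work \cite{Bh}.

\subsection{Localization}
It suffices to prove the vanishing near a closed point $z_0\in Z$, and we may assume that $\cZ$ is affine. Since $V$ is henselian, (b) shows that $\Sigma$ is the disjoint union of finitely many local schemes finite over $V$ and of a scheme with empty special fibre. Remove the pieces which do not contain $z_0$, and shrink again. We may thus assume that \emph{$\cZ$ is affine and $\Sigma$ is finite over $V$}.

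The fibres of $f$ have dimension $\leq n-1$. Hence coherent sheaves on $\cX$, on $X$ and on $\fX$ have no cohomology in degrees $\geq n$.

For $j\geq2$, the sheaves $R^jf_*\Omega^i_{\cX/V}$ and $R^jf_*\Omega^i_X$ are supported on $\Sigma$. The same holds for $R^1f_*\omega_X$ by Lemma~\ref{small}. It then holds for $R^1f_*\omega_{\cX}$, which vanishes on $\cZ_K$ and whose reduction modulo $\pi$ embeds in $R^1f_*\omega_X$. Therefore
\begin{equation}\label{finite}
H^j(\cX,\Omega^i)\ \text{ and }\ H^j(X,\Omega^i)\ \text{ are finite $V$-modules for } i+j>n.
\end{equation}
Moreover $H^j(\cX,\omega_{\cX})$ has finite length for $j>0$.

It follows that $H^m_{\rm dR}(\cX/V)$ is finite over $V$ for $m>n$. The Hodge and de Rham cohomology complexes of $\fX$ are the derived $p$-completions of those of $\cX$. Hence
\begin{equation}\label{complete}
H^j(\fX,\Omega^i)=H^j(\cX,\Omega^i)\quad(i+j>n),\qquad H^m_{\rm dR}(\fX/V)=H^m_{\rm dR}(\cX/V)\quad(m>n).
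\end{equation}

For $m>n$, put
$$\rho_m=\sum_{z\in\Sigma(C)}\rk H^m_{\text{\'et}}(f^{-1}(z),\Z_p).$$

\begin{lemma}\label{betti}
For $m>n$, one has $\dim_{\F_p}H^m_{\text{\'et}}(\fX_C,\F_p)=\dim_KH^m_{\rm dR}(\fX/V)[1/p]=\rho_m$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be $\F_p$ or $\Q_p$, and let $S$ be affine and \'etale over $\cZ_C$. Consider the sheaves $R^bf_*\Lambda$ on $\cZ_C$. For $b=0$ the support has dimension $\leq n$. For $b=1,2$ it lies in the locus where the fibres have positive dimension, and this locus has dimension $\leq n-2$ because $f$ is generically finite. For $b\geq3$ it lies in the finite set $\Sigma_C$.

By Artin vanishing, $H^a(S,R^bf_*\Lambda)=0$ whenever $a>0$ and $a+b>n$. The Leray spectral sequence thus gives
$$H^m_{\text{\'et}}(\cX\times_{\cZ}S,\Lambda)=H^0(\Sigma\times_{\cZ}S,R^mf_*\Lambda)\qquad(m>n).$$

Take $S=\cZ_C$ and $\Lambda=\Q_p$. We find that the $m$-th Betti number of $\cX_C$ is $\rho_m$. This is also the dimension of $H^m_{\rm dR}(\cX_K)$, so \eqref{complete} gives the assertion on de Rham cohomology.

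Next take $\Lambda=\F_p$ and pass to the limit over the $S_\alpha$ of \eqref{tube}. The scheme $\Sigma_{\cO_C}$ is finite over $\cO_C$, so it is already henselian along $p$. The limit is therefore $\bigoplus_{z\in\Sigma(C)}H^m_{\text{\'et}}(f^{-1}(z),\F_p)$. It has dimension $\rho_m$, by (c) in degrees $m$ and $m+1$.
\end{proof}

Let $M$ be the prismatic cohomology of $\fX$.

\begin{proposition}\label{free}
For $m>n$, the $\fS$-module $H^m(M)$ is free of rank $\rho_m$.
\end{proposition}

\begin{proof}
By (P1), the complex $M\otimes^L_{\fS}k$ has a filtration with graded pieces $R\Gamma(X,\Omega^i)[-i]$. Its cohomology vanishes in degrees $\geq2n$, and is finite-dimensional in degrees $>n$ by \eqref{finite}. Since $M$ is derived complete, $H^m(M)=0$ for $m\geq2n$. For such $m$ we also have $\rho_m=0$.

We proceed by descending induction. Let $m>n$, suppose that the result holds in degrees $>m$, and put $H=H^m(M)$. Then $M$ is the direct sum of $\tau^{\leq m}M$ and of finite free modules placed in degrees $>m$. Hence the formation of $H^m$ commutes with base change. In particular $H\otimes_{\fS}k$ is finite-dimensional, so $H$ is finitely generated.

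\emph{Step 1: the $k[[u]]$-module $H/p$ is free.} This step adapts the length argument used for proper formal schemes in low degrees by Min \cite{Mi} and by Li and Liu \cite{LL}. By (P3), we have a map
$$\psi:\ H/p\simeq H^m(N^n/p)\longrightarrow H^m(N^0/p)=\varphi^*(H/p).$$
It is the composite of the maps $H^m(N^{i+1}/p)\to H^m(N^i/p)$ for $0\leq i\leq n-1$, each of which is an isomorphism after inverting $u$.

The cokernel of the $i$-th map embeds in $H^m(\Mb^{\leq i}/p)$, which is killed by $u^e$. The complex $\Mb^{\leq i}/p$ has cohomology only in degrees $\leq i+n-1$, so this cokernel vanishes for $i=0,1$. Thus the cokernel of $\psi$ is killed by $u^a$, where $a=e(n-2)$.

Let $T$ be the torsion submodule of $H/p$, and let $\ell$ be its length. The torsion submodule of $\varphi^*(H/p)$ is $\varphi^*T$. It has length $p\ell$ and is generated by at most $\ell$ elements. Since $\psi[1/u]$ is injective, we have $\psi^{-1}(\varphi^*T)=T$, and hence $u^a\varphi^*T\subset\psi(T)$. Comparing lengths gives
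$$(p-a)\,\ell\leq\ell.$$
By (a) we have $p-a>1$, so $\ell=0$.

\emph{Step 2: the rank $r$ of $H/p$ is at most $\rho_m$.} Derived completion is right exact, and $H/p$ is finite free. So the $m$-th cohomology group of the complex in (P4) is $(H/p)\otimes_{k[[u]]}C^\flat$. This is a vector space of dimension $r$ over the algebraically closed field $C^\flat$, on which $\varphi$ acts by a Frobenius-semilinear bijection. Its fixed vectors form an $\F_p$-vector space of dimension $r$. By (P4), this space is a quotient of $H^m_{\text{\'et}}(\fX_C,\F_p)$. Lemma~\ref{betti} gives $r\leq\rho_m$.

\emph{Step 3: conclusion.} By \S\ref{prism}, the module $H[1/p]$ is free over $\fS[1/p]$. By (P2), we have $(\varphi^*H)\otimes_{\fS}V=H^m_{\rm dR}(\fX/V)$. The rank of $H[1/p]$ is therefore $\rho_m$, by Lemma~\ref{betti}. Thus $H$ has generic rank $\rho_m$ and is generated by $r\leq\rho_m$ elements. Since $\fS$ is a domain, $H$ is free of rank $\rho_m$.
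\end{proof}

\subsection{Proof of Theorem~\ref{main}, (i)$\Rightarrow$(ii)}
Here $n=3$. Since $\rho_5=0$, we have $H^m(M)=0$ for $m\geq5$. By (P1), $H^2(\fX,\Omega^3)$ is a quotient of $H^5(\Mb)=0$. So $H^2(\cX,\omega_{\cX})=0$ by \eqref{complete}.

Put $H=H^4(M)$, which is free. The complex $\Mb^{\leq i}$ has cohomology only in degrees $\leq i+2$. By (P3), this has two consequences.
\begin{itemize}
\item The group $H^5(N^2)$ lies between $H^5(N^3)\simeq H^5(M)=0$ and $H^5(\Mb^{\leq2})=0$, so it vanishes. Hence the cokernel of $\varphi_2:H^4(N^2)\to H$ is $H^1(\fX,\Omega^3)=H^1(\cX,\omega_{\cX})$.
\item The map $H^4(N^2)\to H^4(N^0)=\varphi^*H$ is surjective, and its kernel is killed by $E^2$.
\end{itemize}
As $H$ is torsion-free, $\varphi_2$ factors through $\varphi^*H$. We obtain an exact sequence
$$\varphi^*H\longrightarrow H\longrightarrow H^1(\cX,\omega_{\cX})\longrightarrow0 .$$
The first map is a square matrix over the two-dimensional local ring $\fS$. The support of its cokernel is the zero locus of its determinant, so it is empty or has dimension $\geq1$. But $H^1(\cX,\omega_{\cX})$ has finite length. Hence it is zero. \qed

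\subsection{Proof of Theorem~\ref{higher}}
Let $m>n$. By Proposition~\ref{free} and (P2), the space $H^m_{\rm dR}(X/k)$ has dimension $\rho_m$. Using \eqref{DI1}, and then the Hodge spectral sequence of $\cX_K$, we get
$$\sum_{i+j=m}h^j(X,\Omega^i)=\rho_m\leq\sum_{i+j=m}\rk_WH^j(\cX,\Omega^i)\leq\sum_{i+j=m,\ i<n}h^j(X,\Omega^i).$$
The last inequality holds because $H^{m-n}(\cX,\omega_{\cX})$ is torsion, and because $H^j(\cX,\Omega^i)$ is a finite module whose reduction modulo $p$ embeds in $H^j(X,\Omega^i)$. It follows that $H^{m-n}(X,\omega_X)=0$ for all $m>n$, as required. \qed

\section{Proof of the corollaries}

The passage from local to global vanishing needs only a lifting of $X$ modulo $p^2$.

\begin{proposition}\label{global}
Let $X$ be a smooth projective $k$-variety of dimension $n\leq p$ which lifts to $W_2(k)$. Let $f:X\to Z$ be a generically finite morphism to a projective $k$-scheme, with only finitely many fibres of dimension $\geq2$. Suppose that $R^jf_*\omega_X=0$ for $j>0$. Then $H^b(X,f^*A^{-1})=0$ for all $b<n$ and all ample line bundles $A$ on $Z$.
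\end{proposition}

\begin{proof}
Let $D$ be the union of the fibres of dimension $\geq2$, and put $U=X\setminus D$ and $L=f^*A$. For $i+j<n$, the sheaf $\mathcal R^{i,j}=R^{n-j}f_*\Omega^{n-i}$ is supported on the finite set $f(D)$. Let $\ell^{i,j}$ be its length. By hypothesis $\ell^{0,j}=0$. Consider the maps
$$\alpha^{i,j}_a:\ H^j_D(X,\Omega^i\otimes L^{-a})\longrightarrow H^j(X,\Omega^i\otimes L^{-a})\qquad(i+j<n).$$
By \S\ref{dual}, the map $\alpha^{i,j}_a$ is dual to the edge map
$$H^{n-j}(X,\Omega^{n-i}\otimes L^a)\longrightarrow H^0(Z,\mathcal R^{i,j}\otimes A^a).$$
So its source has dimension $\ell^{i,j}$ for every $a$, and it is bijective for large $a$ by Serre vanishing.

It follows that $H^j(U,\Omega^i\otimes L^{-a})=0$ for $i+j\leq n-2$ and large $a$. By \eqref{DI2} applied to $U$, the same holds for $a=1$. Hence all the maps $\alpha^{i,j}_1$ are injective. On the other hand, \eqref{DI2} applied to $X$ with $r$ large gives
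$$\sum_{i+j=b}h^j(X,\Omega^i\otimes L^{-1})\leq\sum_{i+j=b}\ell^{i,j}\qquad(b<n).$$
So all the maps $\alpha_1^{i,j}$ are bijective. The case $i=0$ is the proposition.
\end{proof}

\subsection{Proof of Corollary~\ref{kv}}
Suppose first that $\dim X=3$. Then $X\to Z$ is generically finite. So is $\cX_K\to\cZ_K$, since $\cX$ is irreducible and the quasi-finite locus is open. We have $e=1<p-1$, so Theorem~\ref{main} and Proposition~\ref{global} apply.

If $\dim X>3$, choose a general very ample divisor $X'\subset X$ cut out by a hyperplane for a projective embedding of $\cX$. It lifts to a smooth divisor of $\cX$, and $\dim f(X')\geq3$. For $b\leq2$ we have $H^b(X,f^*A^{-1}(-X'))=0$ by \cite[cor.~2.8]{DI}. Thus $H^b(X,f^*A^{-1})$ embeds in $H^b(X',f^*A^{-1})$, and we conclude by induction.

For the last assertions, take for $f$ the morphism to projective space defined by $\cL$, and use Serre duality and cohomology and base change. \qed

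\subsection{Proof of Corollary~\ref{isolated}}
By Proposition~\ref{global}, it suffices to show that $R^jf_*\omega_X$ vanishes, for $j>0$, at each point $z$ with $\dim f^{-1}(z)>0$. We shall lift the contraction of this fibre.

Let $\cX$ be a smooth projective lifting of $X$, and $\fX$ its completion. Choose an affine neighbourhood $Z_0$ of $z$ such that $f$ is an isomorphism over $Z_0\setminus\{z\}$. Let $\fX_0\subset\fX$ be the open formal subscheme with special fibre $X_0=f^{-1}(Z_0)$, and put $R=H^0(\fX_0,\cO)$.

The space $H^1(X_0,\cO)$ is finite-dimensional. So the derived $p$-complete module $H^1(\fX_0,\cO)$ is finite over $W$, and $R/p$ is a subalgebra of finite codimension in $\cO(Z_0)$. It follows that $R/p$ is of finite type over $k$ and that $\cO(Z_0)$ is finite over it. Hence $R$ is noetherian and $\fX_0\to\Spf R$ is proper.

An ample line bundle on $\cX$ is relatively ample for this morphism. By Grothendieck's existence theorem, $\fX_0$ is the completion of a projective $R$-scheme $\cY$, and $H^0(\cY,\cO)=R$. Let $\Spec(R/I)$ be the reduced locus over which the fibres of $\cY$ have positive dimension. Its special fibre is a point, so it is finite over $W$. Over its complement, $\cY\to\Spec R$ is an isomorphism.

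The schemes $\cY_a=\cY\otimes_RR/I^a$ are proper over $W$. Their $p$-adic completions are closed in $\fX_0$ and, being proper, closed in $\fX$. By the existence theorem again, the $\cY_a$ are closed subschemes of $\cX$, and they are the infinitesimal neighbourhoods of $\cY_1$ in $\cX$. So $\cX$ and $\cY$ have the same completion along $\cY_1$.

The map from this completion to the $I$-adic completion of $\Spec R$ is the completion of a modification, hence a formal modification in Artin's sense. Artin's theorem on the existence of contractions \cite[th.~3.1]{Ar} now provides a proper morphism $g:\cX\to\cZ$ to an algebraic space of finite type over $W$, which contracts $\cY_1$ onto $\Spec(R/I)$ and is an isomorphism elsewhere. It is projective because $\cX$ is.

Apply Theorem~\ref{main} on \'etale charts of $\cZ$. We get $R^jg_*\omega_X=0$ for $j>0$. The set $f^{-1}(z)$ is a connected component of a fibre of $g$. By the theorem on formal functions, the completion of $R^jf_*\omega_X$ at $z$ is a direct summand of a completed stalk of $R^jg_*\omega_X$, so it vanishes. \qed

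\section{The case of large ramification}

Suppose now that $e\geq p-1$. We construct a counterexample to condition (ii) of Theorem~\ref{main}. It uses the deformation from Artin--Schreier theory to Kummer theory of \cite{SOS}, together with linear sections of a quotient in the manner of Godeaux and Serre. For earlier uses of wild quotients against Grauert--Riemenschneider vanishing in characteristic $p$, see \cite{BBK}.

\subsection{A smooth quotient}
Since $\pi^{p-1}$ divides $p$, the polynomial
$$P(s,y)=\frac{(s+\pi y)^p-s^p}{\pi^p}$$
has coefficients in $V$. It is monic of degree $p$ in $y$. Its reduction modulo $\pi$ is $y^p+c\,s^{p-1}y$, where $c\in k$ is the class of $p/\pi^{p-1}$. The scheme $G=\Spec V[g]/(P(1,g))$ is a finite flat group scheme for the law $g+g'+\pi gg'$, and $(1+\pi g)^p=1$ on $G$.

Let $T$ be the total space of the line bundle $\cO(-1)$ on $\PP^2_V$, and let $t$ be the tautological section of $\cO(-1)$ on $T$. Let $Y\to T$ be the $\PP^7$-bundle with homogeneous coordinates
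$$a_1,\dots,a_4\in H^0(Y,\cO_Y(1)),\qquad b_1,\dots,b_4\in H^0(Y,\cO_Y(1)\otimes\cO(-1)).$$
The group $G$ acts on $Y$ over $\PP^2_V$ by
$$g\cdot(t,a_i,b_i)=\big((1+\pi g)t,\ a_i,\ b_i+g\,t\,a_i\big).$$
The quotient $Q=Y/G$ has relative dimension $10$ over $V$. It is projective over the cone
$$\cZ_0=\Spec\bigoplus_{m\geq0}H^0(\PP^2_V,\cO(pm)),$$
which has relative dimension $3$.

Trivialize $\cO(1)$ on a standard affine plane in $\PP^2_V$, with coordinates $x_1,x_2$. On the chart $a_i\neq0$ put
$$y_i=\frac{b_i}{a_i},\qquad s_i=t-\pi y_i,\qquad v_{ij}=\frac{b_j-a_jy_i}{a_i}\quad(j\neq i),\qquad \nu_i=P(s_i,y_i)=\frac{t^p-s_i^p}{\pi^p}.$$
The functions $s_i$, $v_{ij}$ and $\nu_i$ are invariant. The ring of the chart is obtained from the polynomial ring
$$V[x_1,x_2,\ a_j/a_i,\ v_{ij},\ s_i,\ \nu_i]$$
by adjoining the root $y_i$ of $P(s_i,y)=\nu_i$. This extension has prime degree, the action is nontrivial, and the polynomial ring is normal. So the polynomial ring is the whole ring of invariants.

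The four open sets $a_i\neq0$ thus cover a smooth open subscheme $Q^\circ\subset Q$. Its complement in $Q_k$ has dimension $6$. On $Q^\circ_k$ we have $s_i=t$, and the preimage of the vertex of the cone is set-theoretically the smooth divisor $t=0$. The section $w_{ij}=y_j-y_i=(a_i/a_j)v_{ij}$ is regular on $Q$ where $a_ia_j\neq0$. Writing $\wp(x)=x^p+cx$, we have on $Q^\circ_k$ the identity of rational functions
\begin{equation}\label{cocycle}
\wp\Big(\frac{w_{ij}}t\Big)=\frac{\nu_j}{t^p}-\frac{\nu_i}{t^p}.
\end{equation}
These functions do not depend on the trivialization of $\cO(1)$.

\subsection{The threefold}
Embed $Q$ as a locally closed subscheme of a projective space over $V$. Let $\cX$ be its intersection with seven hyperplanes whose reductions are general. By Bertini's theorem, the special fibre $X$ is a smooth irreducible threefold contained in $Q^\circ_k$, and $D=X\cap\{t=0\}$ is a smooth irreducible surface.

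The general fibre of $Q_k$ over the cone is projective of dimension $7$, so it meets $X$. Hence $X$ is generically finite over the cone. Since $\nu_1$ is one of the coordinates on the divisor $t=0$ of $Q_k^\circ$, its differential remains nonzero on the general linear section $D$. In particular $\nu_1|_D$ is not a $p$-th power in $k(D)$.

The scheme $\cX$ is smooth along $X$. Its non-smooth locus and its irreducible components not meeting $X$ have closed image in $\cZ_0$, disjoint from the special fibre. Let $\cZ$ be the complement of this image, and replace $\cX$ by the preimage of $\cZ$. Then $\cX$ is smooth of relative dimension $3$, and $f:\cX\to\cZ$ is projective and generically finite.

\subsection{Failure of vanishing}
Suppose that $R^jf_*\omega_{\cX}=0$ for all $j>0$. Then the same holds on $X$. The surface $D$ is the fibre over the vertex, so \S\ref{dual} gives $H^1_D(X,\cO_X)=H^2_D(X,\cO_X)=0$. Equivalently, the sheaf $\mathcal P=\cO_X(*D)/\cO_X$ of polar parts along $D$ satisfies
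$$H^0(X,\mathcal P)=H^1(X,\mathcal P)=0.$$

The functions $w_{ij}/t$ define a \v Cech cocycle with values in $\mathcal P$, for the covering of $X$ by the sets $X_i=\{a_i\neq0\}$. So there are $\gamma_i\in\mathcal P(X_i)$ with $w_{ij}/t=\gamma_j-\gamma_i$. The additive map $\wp$ acts on $\mathcal P$. By \eqref{cocycle}, the sections $\nu_i/t^p-\wp(\gamma_i)$ glue to a global section of $\mathcal P$, which must be zero.

Let $\gamma\in k(X)$ represent $\gamma_1$ at the generic point of $D$. Then $\nu_1/t^p-\gamma^p-c\gamma$ is regular at this point. It follows that $\gamma$ has at most a simple pole along $D$, and that
$$\nu_1|_D=\big((t\gamma)|_D\big)^p.$$
This is a contradiction. Hence (ii) fails when $e\geq p-1$, and Theorem~\ref{main} is proved. \qed

\end{document}
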